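# Two convex curves in parallel planes bound no minimal surface of positive genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Meeks' convex curve conjecture: a compact connected minimal surface in $\mathbb R^3$ bounded by two convex curves in parallel planes is an annulus. No smoothness, symmetry or stability is assumed. For smooth curves we also allow non-parallel planes.

## 1. Introduction

A *convex curve* is the boundary of a compact convex planar set with nonempty interior. A *compact minimal surface bounded by* $\Gamma$ is a continuous map $X:M\to\mathbb R^3$ of a compact Riemannian surface with boundary which is conformal and harmonic in the interior and maps $\partial M$ homeomorphically onto $\Gamma$. Branch points, self-intersections and non-orientable $M$ are allowed.

**Previous results.** Shiffman [Sh] proved that a minimal *annulus* bounded by convex curves in parallel planes meets every intermediate plane in a convex curve, and in a circle if both boundary curves are circles. Meeks [Me] conjectured in 1978 that every compact connected minimal surface with such a boundary is an annulus. The main partial results are these.

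- Schoen [Sc] proved the conjecture when the curves share two planes of symmetry perpendicular to their planes.
- Meeks and White [MW1, MW2] proved it for certain stable surfaces. They also showed that two smooth convex curves in parallel planes bound at most two minimal annuli, and extended this count to pairs lying on the boundary of their convex hull.
- Ros [Ro] proved it when one curve is a perpendicular translate of the other.
- Ekholm, White and Wienholtz [EWW] showed that the surface is always embedded.
- Traizet [Tr] treated planes that are sufficiently close together.

In November 2026, Tkachev [Tk] reformulated the conjecture and recorded it as open, even for two circles with different axes. We prove it in full.

**Theorem 1.** *Let $\Gamma_0,\Gamma_1$ be convex curves in planes $\Pi_0,\Pi_1$. Assume that either*

*(a) the planes are parallel and distinct, or*

*(b) the curves are regular and $C^\infty$, and neither meets the plane of the other.*

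*Then every compact connected minimal surface bounded by $\Gamma_0\cup\Gamma_1$ is an embedded annulus.*

Combining this with the theorems of Shiffman and Meeks–White quoted above, and with Riemann's classification of minimal surfaces foliated by circles in parallel planes, gives the following.

**Corollary.** *Two smooth convex curves in distinct parallel planes bound at most two compact connected minimal surfaces. If the curves are circles, every such surface is a piece of a catenoid or of a Riemann example.*

**The method.** Our proof resembles Hauswirth's uniqueness argument [Ha, Theorem 3], which follows Shiffman and Fang. That argument takes a canonical Jacobi field that is nonzero if the conclusion fails, uses the geometry of plane sections to force many nodal domains, and contradicts a spectral bound. There the field is Shiffman's, the count is the four-vertex theorem, and the bound is the hypothesis that the index is at most one.

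In genus $g>0$ the Shiffman field has poles, and we have no index hypothesis. Our proof has three analogous steps, with different ingredients.

- *The field* is the difference of the support function at two points with the same normal (compare [RT]). We select the two points by minimax over homology classes.
- *The count* comes from convexity and linking numbers. They give a space of dimension $g(g+1)$ over $\mathbb F_2$ whose elements play the role of nodal domains. At most half of this dimension is present over any point of the sphere, and strictly less on an open set.
- *The spectral bound* is universal: each dimension needs at least half of the sphere. For a single function this is the Faber–Krahn argument of Barbosa and do Carmo [BdC]. Section 2 proves the vector-space version.

All homology groups and abstract vector spaces below are over $\mathbb F_2$.

## 2. A Faber–Krahn inequality for vector spaces

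Let $E$ be a vector space of finite dimension $d$. A *gauge* on $E$ is a function $u:E\to[0,\infty)$ with
$$u(0)=0,\qquad u(\beta+\beta')\le\max\{u(\beta),u(\beta')\}.$$
For $r\ge0$, the set $K_r(u)=\{u\le r\}$ is a subspace. The *values* $s_1(u)\ge\dots\ge s_d(u)\ge0$ of $u$ are defined by
$$\#\{j:s_j(u)>r\}=\operatorname{codim}K_r(u)\qquad(r\ge0).$$
They are 1-Lipschitz functions of $u$ in the sup norm. Put $\operatorname{rk}u=\operatorname{codim}K_0(u)$.

A subspace $U$ carries the restricted gauge $u|_U$, and $E/U$ carries the gauge $(u/U)(\beta+U)=\min_{\beta+U}u$. For two gauges put
$$u\vee u'=\max\{u,u'\},\qquad (u\wedge u')(\beta)=\min_{\beta_1+\beta_2=\beta}\max\{u(\beta_1),u'(\beta_2)\}.$$
Their subspaces $K_r$ are $K_r(u)\cap K_r(u')$ and $K_r(u)+K_r(u')$. Counting dimensions gives two identities of multisets:

- **(G1)** The values of $u$ are those of $u|_U$ together with those of $u/U$.
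- **(G2)** The values of $u\vee u'$ and $u\wedge u'$ together are those of $u$ and $u'$ together.

A *family* is a Lipschitz map $x\mapsto u_x$ from the unit sphere $\mathbb S^3$ to gauges on $E$. With $\mu$ the uniform probability measure, set
$$\mathcal D(u)=\sum_j\int|\nabla s_j(u_x)|^2d\mu,\qquad \mathcal Q(u)=\sum_j\int s_j(u_x)^2d\mu,\qquad \rho(u)=\int\operatorname{rk}u_x\,d\mu .$$
The gradients of two Lipschitz functions agree almost everywhere on the set where the functions agree. So by (G1), each of these three quantities for $u$ is the sum of the corresponding quantities for $u|_U$ and $u/U$.

For $e\in\mathbb S^3$, let $x^e$ be the reflection of $x$ in $e^\perp$. Define the *polarization*
$$(P_eu)_x=\begin{cases}u_x\vee u_{x^e},&x\cdot e\ge0,\\ u_x\wedge u_{x^e},&x\cdot e\le0.\end{cases}$$
The two formulas agree on $e^\perp$ and use only maxima and minima. Thus $P_e$ is continuous in the uniform norm, and it increases neither that norm nor the Lipschitz constant. By (G2) it preserves $\mathcal D$, $\mathcal Q$ and $\rho$.

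Call $u$ *polarized* if $P_eu=u$ for some $e$. This means that $u_x\ge u_{x^e}$ whenever $x\cdot e\ge0$. Every family $P_eu$ is polarized, and the property passes to restrictions and quotients.

Let $\lambda(\alpha)$ be the first Dirichlet eigenvalue of a cap of measure $\alpha$ in $\mathbb S^3$. It is strictly decreasing, and $\lambda(1/2)=3$.

**Proposition 2.** *Let $0<\alpha<1$, and let $u$ be a polarized family such that*
$$\rho(u/U)\le\alpha\dim(E/U)\quad\text{for every subspace }U\subset E.\tag{1}$$
*Then $\mathcal D(u)\ge\lambda(\alpha)\mathcal Q(u)$.*

*Proof.* We use induction on $d$. Let $\mathcal O$ be the set of all families $P_{e_k}\cdots P_{e_1}u$ with $k\ge1$. They are polarized and have the same $\mathcal D,\mathcal Q,\rho$ as $u$. In particular they satisfy (1) for $U=0$ and $U=E$.

*Case 1: some member of $\mathcal O$ violates (1).* This cannot happen when $d=1$. Fix the number $k$ of polarizations defining that member, and consider $w=P_{e_k}\cdots P_{e_1}u$ as a function of $(e_1,\dots,e_k)\in(\mathbb S^3)^k$.

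The finite-valued map $x\mapsto K_0(w_x)$ depends continuously, in measure, on these parameters. This follows by induction on $k$ from the formulas for $K_0$, because the orthogonal group acts continuously on $L^1(\mathbb S^3)$. Hence
$$m(w)=\max_{0\ne U\ne E}\big(\rho(w/U)-\alpha\dim(E/U)\big)$$
is continuous on the connected space $(\mathbb S^3)^k$. It is positive somewhere. It is nonpositive at $(e,\dots,e)$, where $P_eu=u$. So it vanishes for some $w$.

This $w$ satisfies (1), with equality for some $0\ne U\ne E$. Then $w/U$ satisfies (1). So does $w|_U$, because for $U'\subset U$,
$$\rho\big((w|_U)/U'\big)=\rho(w/U')-\rho(w/U)\le\alpha\dim(U/U').$$
Apply the induction hypothesis to $w|_U$ and $w/U$, and add.

*Case 2: every member of $\mathcal O$ satisfies (1).* We adapt the compactness argument of Baernstein and Taylor [BT]. The uniform closure $\overline{\mathcal O}$ is compact and invariant under polarization. Its members $w$ satisfy $\mathcal D(w)\le\mathcal D(u)$ and $\mathcal Q(w)=\mathcal Q(u)$. They also satisfy (1), by lower semicontinuity of the rank and Fatou's lemma.

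Write $|w_x|=\sum_js_j(w_x)=\int_0^\infty\operatorname{codim}K_r(w_x)\,dr$. Fix $n\in\mathbb S^3$, and let $w\in\overline{\mathcal O}$ maximize $J(w)=\int(x\cdot n)|w_x|\,d\mu$. If $e\cdot n>0$, then
$$0\ge J(P_ew)-J(w)=\int_{x\cdot e>0}2(x\cdot e)(e\cdot n)\big(|w_x\vee w_{x^e}|-|w_x|\big)\,d\mu .$$
The integrand is continuous and nonnegative, so it vanishes. Thus $w_x\ge w_{x^e}$ for $x\cdot e>0$. Taking $e=(x-y)/|x-y|$ gives $w_x\ge w_y$ whenever $x\cdot n>y\cdot n$.

Suppose $w_y\ne0$, and put $U=K_0(w_y)\neq E$. Then $w/U$ has full rank on the cap $\{x\cdot n>y\cdot n\}$. By (1), this cap has measure at most $\alpha$. So every $s_j(w_x)$ vanishes outside the cap of measure $\alpha$ centred at $n$, and
$$\mathcal D(u)\ge\mathcal D(w)\ge\lambda(\alpha)\mathcal Q(w)=\lambda(\alpha)\mathcal Q(u).\qquad\square$$

## 3. The surface and its minimax levels

### Embeddedness and collars

Let $X:M\to\mathbb R^3$ be as in Theorem 1. Let $t_i$ be the signed distance to $\Pi_i$ that is positive on the other curve. Choose coordinates so that $t_0(p)=p_3$. By the maximum principle, $t_0$ and $t_1$ are positive on the interior of $M$.

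We recall the proof of embeddedness. By the density estimate of [EWW], the density of $X$ at a point $p\notin\Gamma_0\cup\Gamma_1$ is at most $1/2\pi$ times the length of the radial projection of the boundary to the unit sphere about $p$. For $p\notin\Pi_0\cup\Pi_1$, each $\Gamma_i$ projects to a convex curve in an open hemisphere, of length less than $2\pi$. So the density is less than $2$. Hence $X$ is injective and has no interior branch points.

We identify $M$ with its image. It is not planar, so its interior flat points are isolated.

The harmonic function $t_i$ extends across $\Gamma_i$ by Schwarz reflection in a conformal chart, and its gradient there is nonzero by Hopf's lemma. In case (b), this fact and classical boundary regularity [DHT, Ch. 2] show that $M$ is smoothly embedded up to the boundary. In both cases we can fix $\delta>0$ such that the sets $M\cap\{t_i\le\delta\}$ are disjoint collars, foliated by regular level circles of $t_i$.

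For $0<\varepsilon\le\delta$, put
$$M_\varepsilon=M\cap\{t_0\ge\varepsilon,\ t_1\ge\varepsilon\}.$$
Its boundary curves are analytic, though not necessarily convex. There are homeomorphisms $\iota_\varepsilon:M\to M_\varepsilon$ converging uniformly to the identity. We use them to identify $H_1(M_\varepsilon,\partial M_\varepsilon)$ with the finite vector space
$$H=H_1(M,\partial M).$$

### Levels

Let $\Sigma$ be $M$ or $M_\varepsilon$, and write $\ell_a(p)=a\cdot p$ for $a\in\mathbb R^3$. For $0\ne v\in H$ define
$$\varphi_v(a)=\sup_{[\gamma]=v}\ \min_\gamma\ell_a,\qquad \psi_v(a)=\inf_{[\gamma]=v}\ \max_\gamma\ell_a=-\varphi_v(-a),$$
where $\gamma$ runs over relative cycles in $\Sigma$. Put $\varphi_0=+\infty$ and $\psi_0=-\infty$.

For $v\neq0$ these functions are Lipschitz and positively homogeneous of degree one. Those of $M_\varepsilon$ converge locally uniformly to those of $M$. Also $\varphi_{v+v'}\ge\min\{\varphi_v,\varphi_{v'}\}$, so
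$$H^{>c}(a)=\{v:\varphi_v(a)>c\},\qquad H^{\ge c}(a)=\{v:\varphi_v(a)\ge c\}$$
are subspaces.

Fix $a\ne0$ and $c\in\mathbb R$. Call the level $\{\ell_a=c\}$ *tame* if

- $\Sigma$ is smooth up to its boundary near this level;
- all critical points of $\ell_a|_\Sigma$ on the level are nondegenerate;
- all zeros of $(\ell_a-c)|_{\partial\Sigma}$ have finite order.

A tame level is a finite graph. Its *vertices* are its critical points and its points on $\partial\Sigma$. Near a vertex $p$, the set $\Sigma\cap\{\ell_a>c\}$ consists of finitely many *sectors*.

By the maximum principle, every component of $\Sigma\cap\{\ell_a>c\}$ meets $\partial\Sigma$. So for each sector $\sigma$ there is a path $\gamma_\sigma$ that leaves $p$ through $\sigma$, ends on $\partial\Sigma$, and has $\ell_a>c$ except at $p$. Two choices of $\gamma_\sigma$ differ by an element of $H^{>c}(a)$: cut the corner at $p$ inside $\sigma$.

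If $p\in\partial\Sigma$, then $\gamma_\sigma$ is a relative cycle. If $\sigma$ contains a boundary arc issuing from $p$, we take $\gamma_\sigma\subset\partial\Sigma$, so that its class is zero. Otherwise we call $\sigma$ *free*.

If $p$ is an interior nondegenerate critical point, it is a saddle with two sectors $\sigma,\sigma'$. We call
$$v(p,a)=[\gamma_\sigma+\gamma_{\sigma'}]\in H^{\ge c}(a)$$
a *saddle class*. It is well defined modulo $H^{>c}(a)$. This definition does not require the rest of the level to be tame.

**Lemma 3.** *At a tame level, $H^{\ge c}(a)/H^{>c}(a)$ is spanned by the saddle classes and the classes $[\gamma_\sigma]$ of the free sectors.*

*Proof.* Triangulate $\Sigma$ with the level as a subcomplex. Then $\{\ell_a\ge c\}$ is a deformation retract of a neighbourhood, by a deformation preserving $\partial\Sigma$. So each $v\in H^{\ge c}(a)$ is represented by a simplicial cycle in $\{\ell_a\ge c\}$.

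Away from the vertices, push this cycle into $\{\ell_a>c\}$. Near the vertices, deform it within the sectors so that it consists of initial segments of the paths $\gamma_\sigma$, with coefficients $n_\sigma\in\mathbb F_2$. At an interior saddle the cycle has no boundary, so $n_\sigma=n_{\sigma'}$. Subtracting $\sum n_\sigma\gamma_\sigma$ leaves a relative cycle in $\{\ell_a>c\}$. $\square$

The next lemma contains the Jacobi equation for the support function.

**Lemma 4.** *Let $p$ be a non-flat interior point of $\Sigma$, and let $a_0\ne0$ be normal at $p$. For $a$ near $a_0$, let $p(a)$ be the critical point of $\ell_a$ near $p$. Then $h(a)=a\cdot p(a)$ is harmonic. Moreover, one fixed class $v$ is a saddle class for $(p(a),a)$ for all $a$ near $a_0$. In particular $\varphi_v\ge h$ near $a_0$.*

*Proof.* Since $a$ is normal at $p(a)$, we have $\nabla h=p(a)$. The derivative of $p(a)$ vanishes in the direction $a$. On $a^\perp$ it equals $\pm|a|^{-1}(dN)^{-1}$, where $N$ is the Gauss map. This has trace zero by minimality.

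Choose the path $\gamma_\sigma+\gamma_{\sigma'}$ to be smooth near $p$, with $\ell_{a_0}$ having a nondegenerate minimum along it at $p$. Using a chart and a cutoff function, translate a small piece of the path so that it passes through $p(a)$. Along the new path, $\ell_a$ is critical at $p(a)$ and strictly convex on a fixed parameter interval around it. Outside that interval $\ell_a>h(a)$, by continuity. The homology class has not changed. $\square$

## 4. The two-point subsolutions

For a nonzero bilinear form $\beta:H\times H\to\mathbb F_2$, define
$$G_\beta(a)=\max\{\varphi_v(a)-\psi_z(a):\ \beta(v,z)=1\},\qquad f_a(\beta)=\max\{G_\beta(a),0\},$$
and put $f_a(0)=0$. Thus $f_a(\beta)>0$ exactly when some pair with $\beta(v,z)=1$ can be represented with $v$ strictly above and $z$ strictly below a level of $\ell_a$.

Each $f_a$ is a gauge on the space of bilinear forms, and it is Lipschitz in $a$. For a subspace $E$ of forms and $k\le\dim E$, put
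$$S_k(a)=s_1(f_a|_E)+\dots+s_k(f_a|_E).$$

**Proposition 5.** *The functions $G_\beta$ and $S_k$ are subharmonic on $\mathbb R^3$.*

*Proof.* By locally uniform convergence, it suffices to treat $\Sigma=M_\varepsilon$. Let $\mathcal F$ be the finite union of the lines through $0$ that are normal to $\Pi_0$, to $\Pi_1$, or to $\Sigma$ at a flat point. Let $\mathcal N$ be the set of vectors normal to $\Sigma$ at a boundary point. It has measure zero. Fix $a_0\notin\mathcal F$. By analyticity, every level of $\ell_{a_0}$ is tame.

*Step 1: barriers for a basis.* Let $\sigma$ be a free sector at $p\in\partial\Sigma$, on the level $c$. It is then a whole sector of $\{\ell_{a_0}>c\}$ in the larger surface $M$. So we can choose a smooth $\gamma_\sigma:[0,1]\to\Sigma$ and $\eta>0$ with
$$\ell_{a_0}(\gamma_\sigma(s))\ge c+\eta s^m,$$
where $m=1$ if $p$ is not a critical point and $m=2$ if it is. The second case occurs only when $a_0\in\mathcal N$. It follows that
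$$\ell_a(\gamma_\sigma(s))\ge a\cdot p+\eta s^m-C|a-a_0|s .$$
Hence, near $a_0$, the function $\varphi_{[\gamma_\sigma]}(a)$ is at least $a\cdot p$ if $m=1$, and at least $a\cdot p-C'|a-a_0|^2$ if $m=2$.

By Lemma 3, each quotient $H^{\ge c}(a_0)/H^{>c}(a_0)$ has a basis consisting of such classes and of saddle classes chosen as in Lemma 4. Together these form a basis $(v_i)$ of $H$ with two properties:

1. For each $v$, $\varphi_v(a_0)$ is the minimum of $\varphi_{v_i}(a_0)$ over the $v_i$ occurring in $v$.
2. Each $\varphi_{v_i}$ is touched from below at $a_0$ by a smooth function, which is harmonic if $a_0\notin\mathcal N$.

The same construction at $-a_0$ gives a basis $(z_j)$ with these properties for the functions $-\psi_z$.

*Step 2: barriers for $G_\beta$ and $S_k$.* Give a pair $(v,z)$ of nonzero classes the *weight* $\varphi_v(a)-\psi_z(a)$. Each pair defines a functional $\beta\mapsto\beta(v,z)$ on $E$, and $K_r(f_a|_E)$ is the common kernel of the functionals of weight greater than $r$. Choosing independent functionals in order of decreasing weight shows that
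$$S_k(a)=\text{the largest total weight of at most $k$ pairs with independent functionals}.\tag{2}$$
The empty collection is allowed here.

By property 1, the functional of any pair is a sum of functionals of basis pairs $(v_i,z_j)$ whose weights at $a_0$ are at least as large. So at $a_0$ the maximum in (2) is attained by basis pairs, and so is the maximum defining $G_\beta$. These same pairs are admissible for every $a$.

Let $F$ be $S_k$ or $G_\beta$. By property 2, $F$ is touched from below at $a_0$ by a smooth function, which is harmonic if $a_0\notin\mathcal N$.

*Step 3: the exceptional sets.* This is the classical Blaschke–Privalov argument. Let $A_rF(a)$ be the mean of $F$ over the sphere of radius $r$ about $a$, and put
$$\overline\Delta F=\limsup_{r\to0}6r^{-2}(A_rF-F).$$
By Step 2, $\overline\Delta F>-\infty$ off $\mathcal F$, and $\overline\Delta F\ge0$ off $\mathcal F\cup\mathcal N$.

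Let $B$ be a ball disjoint from $\mathcal F$. Choose a lower semicontinuous $\theta\ge0$ in $L^2(B)$ that equals $+\infty$ on the null set $\mathcal N\cap B$. Its Newtonian potential $w$, with $\Delta w=\theta$, is continuous. It satisfies $\liminf_{r\to0}6r^{-2}(A_rw-w)\ge\theta$ at every point of $B$.

For $\tau>0$, the function $F+\tau(w+|a|^2)$ therefore has $\overline\Delta>0$ everywhere in $B$. Its difference with a harmonic function has no local maximum, so it is subharmonic. Letting $\tau\to0$ shows that $F$ is subharmonic off $\mathcal F$. Lines in $\mathbb R^3$ are polar and $F$ is continuous, so $\mathcal F$ is removable. $\square$

From now on all levels refer to $\Sigma=M$. Define a family on $\mathbb S^3\subset\mathbb R^4$ by
$$u_x=f_{(x_1,x_2,x_3)} .$$
It is even in $x_4$, hence polarized. This is the reason for adding a fourth coordinate.

**Corollary 6.** *For every subspace $E$ of bilinear forms, $\mathcal D(u|_E)\le3\,\mathcal Q(u|_E)$.*

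*Proof.* Regarded as a function on $\mathbb R^4$, $S_k$ is subharmonic and homogeneous of degree one. So $\Delta_{\mathbb S^3}S_k+3S_k\ge0$ weakly. Test this against the nonnegative Lipschitz function $s_k-s_{k+1}$, where $s_{\dim E+1}=0$, and sum over $k$. Summation by parts gives the claim. $\square$

## 5. None of the subsolutions vanishes identically

**Proposition 7.** *If $\beta\ne0$, then $f_a(\beta)>0$ for some $a$.*

*Proof.* Suppose that $G_\beta\le0$ everywhere. Since $G_\beta$ is subharmonic and $G_\beta(0)=0$, we have
$$G_\beta\equiv0.\tag{3}$$

For a non-flat interior point $p$ and a unit normal $a$ at $p$, put
$$b(p,a)=\beta\big(v(p,a),\,v(p,-a)\big).$$
This does not depend on the choice of saddle classes. Indeed, changing either class adds the value of $\beta$ on a pair of positive weight, and that value is zero. By Lemma 4, $b$ is locally constant.

*We claim that $b\equiv0$.* Let $\gamma$ be the circle $M\cap\{t_0=\delta\}$. Its class in $H$ is zero. Let $p$ be a point of $\gamma$ farthest from the vertical axis. The normal to $M$ at $p$ is orthogonal to $\gamma$ and is not vertical. So for one of the two unit normals $a$, the function $\ell_a|_\gamma$ has a strict, nondegenerate global minimum at $p$.

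Thus $p$ is not flat, and $\gamma$ leaves $p$ through the two opposite sectors. Let $\gamma_\sigma$ and $\gamma_{\sigma'}$ follow the two halves of $\gamma$ to a common point, and then a common path to $\partial M$. This gives $v(p,a)=[\gamma]=0$, so $b(p,a)=b(p,-a)=0$. The non-flat interior points form a connected set, and the claim follows.

For any unit vector $a$, (3) provides nonzero classes $v,z$ and a number $c$ with
$$\beta(v,z)=1,\qquad \varphi_v(a)=\psi_z(a)=c.\tag{4}$$
We now choose $a$ so that this level is tame, contains exactly one saddle, and has no free sectors for $a$ or for $-a$.

We use the following observation. A nondegenerate critical value of $\ell_a$, on a surface or on a curve, is locally a smooth function of $a$ whose gradient is the critical point. So finitely many distinct nondegenerate critical points have distinct values for generic $a$.

*Case (a).* Scale so that $\Pi_1=\{p_3=1\}$. Relative cycles inside a collar are trivial, so $\psi_z(e_3)\ge\delta$ and $\varphi_v(e_3)\le1-\delta$ for all nonzero $v,z$. Take $a$ so close to $e_3$ that $|\ell_a-p_3|<\delta/4$ on $M$. Then the level in (4) lies in the interior of $M_{\delta/2}$.

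For generic such $a$, the critical points in $M_{\delta/2}$ are nondegenerate and have distinct values. So the level is tame and contains at most one saddle. By Lemma 3 and (4), it contains one.

*Case (b).* For generic $a$, both $\ell_a|_M$ and $\ell_a|_{\partial M}$ are Morse functions, the first has no critical point on $\partial M$, and all their critical values are distinct. Every level is then tame.

A free sector for $a$ can occur only at a local maximum of $\ell_a|_{\partial M}$, and one for $-a$ only at a local minimum. By Lemma 3 and (4), the level $c$ contains a saddle or a boundary maximum, and it also contains a saddle or a boundary minimum. Since the critical values are distinct, it contains exactly one saddle and has no free sectors.

In both cases, call this saddle $q$. By Lemma 3,
$$v\equiv v(q,a)\ \bmod H^{>c}(a),\qquad z\equiv v(q,-a)\ \bmod H^{>-c}(-a).$$
Hence $1=\beta(v,z)=b(q,a)=0$, a contradiction. $\square$

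## 6. The topological count

For small $\varepsilon$, close up $M_\varepsilon$ with the two planar discs $D_0,D_1$ bounded by its boundary curves. The result is an embedded, piecewise smooth, closed surface. So $M$ is orientable. Let $g$ be its genus.

**Proposition 8.** *There is a space $E$ of bilinear forms on $H$, of dimension $g(g+1)$, such that*
$$\operatorname{rk}(f_a|_E)\le\tfrac12g(g+1)\ \text{ for all }a,\qquad \operatorname{rk}(f_a|_E)\le\tfrac12g(g-1)\ \text{ for }a\text{ near }e_3 .$$

*Proof.* Let $W$ and $Y$ be the closures of the bounded and unbounded sides of the closed surface. By Mayer–Vietoris and Alexander duality, the first homology of that surface is the direct sum of
$$V_0=H_1(W)\quad\text{and}\quad Z=H_1(Y).$$
Both have dimension $g$, and the linking number pairs them perfectly.

The space $V=H_1(W,D_0\cup D_1)$ has dimension $g+1$. It contains $V_0$ as the classes with an even number of endpoints on each disc. Inclusion induces a surjection $\pi:H\to V$.

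For large $R$, let $O\subset Y$ be the complement of the bounded open convex set $\{t_0>\varepsilon,\ t_1>\varepsilon,\ |p|<R\}$. It is connected and simply connected, and it contains $\partial M_\varepsilon$. So inclusion induces a surjection
$$\pi':H\to H_1(Y,O)\cong Z .$$
Concretely, $\pi'$ closes up a relative cycle by arbitrary paths in $O$.

Since $H$ is finite, the kernels of $\pi$ and $\pi'$ are constant along some sequence $\varepsilon\to0$. We use only these $\varepsilon$, and regard $V$ and $Z$ as fixed quotients of $H$. Let $E$ consist of the bilinear forms on $V\times Z$, pulled back to $H\times H$. Its dimension is $g(g+1)$.

The rank is zero at $a=0$, so fix $a\ne0$. For $c\in\mathbb R$, put
$$A_c=\pi\{v:\varphi_v(a)>c\},\qquad B_c=\pi'\{z:\psi_z(a)<c\}.$$
We claim that
$$\dim(A_c\cap V_0)+\dim B_c\le g.\tag{5}$$

An element of $A_c\cap V_0$ is represented by a relative cycle in $M\cap\{\ell_a>c\}$ with an even number of endpoints on each $\Gamma_i$. **Because $\Gamma_i$ is convex, $\Gamma_i\cap\{\ell_a>c\}$ is connected.** We may therefore close up the cycle along $\partial M$ without leaving $\{\ell_a>c\}$. An element of $B_c$ is represented by a relative cycle in $M\cap\{\ell_a<c\}$.

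Choose such cycles for all the finitely many elements. For small $\varepsilon$, their images under $\iota_\varepsilon$ lie in the same open half-spaces. The cycles of the second kind can be closed up in $O\cap\{\ell_a<c\}$. Indeed, this set is path connected, because from each point of $O$ there is a ray in $O$ along which $\ell_a$ does not increase.

Closed cycles separated by a plane have linking number zero. So $A_c\cap V_0$ and $B_c$ are orthogonal under a perfect pairing, which proves (5). In particular
$$\dim A_c+\dim B_c\le g+1 .$$

By definition, $K_0(f_a|_E)$ is the annihilator of $\sum_cA_c\otimes B_c\subset V\otimes Z$. Hence
$$\operatorname{rk}(f_a|_E)=\dim\sum_cA_c\otimes B_c .$$
The spaces $A_c$ are nested, and so are the spaces $B_c$. Choose bases $(v_i)$ of $V$ and $(z_j)$ of $Z$ in which each of these spaces is spanned by an initial segment. The sum then lies in the span of the $v_i\otimes z_j$ with $i,j\ge1$ and $i+j\le g+1$. There are $g(g+1)/2$ such tensors.

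Finally, $\psi_z(e_3)\ge\delta$ for every $z\ne0$, while $\ell_{e_3}=0$ on $\Gamma_0$. So for $a$ near $e_3$, the condition $B_c\ne0$ forces $c>\max_{\Gamma_0}\ell_a$. Cycles in $\{\ell_a>c\}$ then have no endpoints on $\Gamma_0$, so $A_c\subset V_0$. By (5), only tensors with $i+j\le g$ occur. There are $g(g-1)/2$ of them. $\square$

## 7. Proof of Theorem 1

Suppose that $g\ge1$, and let $E\ne0$ be the space of Proposition 8. The rank of $u_x|_E$ is at most $\frac12\dim E$ everywhere, and it is strictly smaller on a nonempty open subset of $\mathbb S^3$. Thus
$$\rho(u|_E)<\tfrac12\dim E .$$

As in the construction of a Harder–Narasimhan filtration, choose a nonzero subspace $E'\subset E$ that minimizes
$$\alpha=\frac{\rho(u|_{E'})}{\dim E'} .$$
Then $\alpha<\frac12$. By Proposition 7 and continuity, $\alpha>0$ and $\mathcal Q(u|_{E'})>0$. For every subspace $U\subset E'$, minimality gives
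$$\rho\big((u|_{E'})/U\big)=\rho(u|_{E'})-\rho(u|_U)\le\alpha\dim(E'/U).$$
The family $u|_{E'}$ is polarized, so Proposition 2 yields
$$\mathcal D(u|_{E'})\ge\lambda(\alpha)\,\mathcal Q(u|_{E'})>3\,\mathcal Q(u|_{E'}).$$
This contradicts Corollary 6.

Hence $g=0$. The surface $M$ is embedded, connected and orientable, with genus zero and two boundary components. It is an annulus. $\blacksquare$
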